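\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,algorithm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Exact recovery in the semirandom stochastic block model\\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a nearly-linear-time algorithm for exact recovery in the semirandom stochastic block model with two equal communities and logarithmic degrees. It works down to the information-theoretic threshold, against an adversary who may add any edges inside the communities and delete any edges between them. To our knowledge, this guarantee was previously available only by solving a semidefinite program (SDP) to high accuracy, in superquadratic time. The result follows from a worst-case theorem. If a diagonally dominant SDP of Max-Cut type has a rank-one solution and satisfies strict complementarity with a \emph{relative} gap $\delta$, then that solution can be found exactly with $\tilde O(\delta^{-5})$ linear solves. The main step shows that coarsely computed dual weights yield a certificate of strict complementarity for a nearby SDP whose solution has the same signs. We compute such weights by a first-order method that attains an $\ell_\infty$ guarantee from noisy gradients. The same algorithm reaches the thresholds of the semirandom planted Max-Cut and censored block models.
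\end{abstract}

\section{Introduction}

One reason to recover a planted partition by semidefinite programming is robustness. The standard test of this is the semirandom model of Feige and Kilian~\cite{FK}, which goes back to Blum and Spencer~\cite{BS}. The vertices $1,\dots,n$ are split into two equal communities according to $\sigma\in\{\pm1\}^n$. Each pair is joined independently, with probability $p$ inside a community and $q<p$ across. A \emph{monotone adversary} then inspects the graph, adds any edges inside the communities, and deletes any edges between them. The goal is to output $\pm\sigma$.

The statistical side of this problem is understood. For $p=a\log n/n$ and $q=b\log n/n$, exact recovery is impossible when $\sqrt a-\sqrt b<\sqrt2$, even with no adversary~\cite{ABH,MNS}. When $\sqrt a-\sqrt b>\sqrt2$, an SDP relaxation recovers $\sigma$, and continues to do so after the adversary has acted~\cite{HWX,Ban}.

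The computational side is less satisfactory. Without an adversary, the threshold is attained in nearly linear time~\cite{AS,WZS}. The analyses of these fast algorithms rely on the regular degrees and spectrum of a random graph, and the adversary can destroy both. Recent work on fast robust algorithms either restricts the adversary~\cite{BJK} or settles for approximation~\cite{CDLM}. This leaves the following question.
\begin{quote}
\emph{Is exact recovery against an unrestricted monotone adversary possible in nearly linear time, at the information-theoretic threshold?}
\end{quote}
We show that it is. If $\sqrt a-\sqrt b>\sqrt 2$, our algorithm recovers $\sigma$ with high probability in time $(n+m)\log^{O(1)}n$, where $m$ is the number of edges in its input. It does not need to know $a$ or $b$.

Our starting point is an idea of Wang and K{\i}l{\i}n\c{c}-Karzan~\cite{WK}. They observe that an exact SDP does not need an accurate dual solution. It is enough to locate the dual in a region where the slack matrix is positive definite on a subspace $W$ complementary to the primal solution. Such a \emph{certificate of strict complementarity} turns the SDP into a strongly convex problem in the original variables, where high accuracy is cheap. We follow this plan with a different certificate, whose conditioning the adversary cannot affect and which can be found in polylogarithmically many steps.

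\subsection{Problem setup and assumptions}

For a symmetric $n\times n$ matrix $Q$, consider the relaxation of $\min_{x\in\{\pm1\}^n}x^\intercal Qx$ and its dual:
\begin{equation}\tag{SDP}\label{eq:sdp}
\min_{Y\succeq0}\{\ip{Q,Y}:\ \diag(Y)=\one\}\ \geq\ \max_{\gamma\in\R^n}\{\one^\intercal\gamma:\ Q-\Diag(\gamma)\succeq0\}.
\end{equation}
Given $\sigma\in\{\pm1\}^n$, set
\[
\gamma^*_i:=\sigma_i(Q\sigma)_i,\qquad \Gamma^*:=\Diag(\gamma^*),\qquad S:=Q-\Gamma^*,
\]
so that $S\sigma=0$. We make two assumptions, in terms of known parameters $\delta\in(0,1]$ and $N\geq\max(n,1/\delta,1000)$.

\begin{assumption}\label{as:dd}
It holds that $Q\preceq NI$ and $Q_{ii}\geq1+\sum_{j\neq i}|Q_{ij}|$ for all $i$. In particular, $Q\succeq I$.
\end{assumption}

\begin{assumption}\label{as:sc}
There are $\sigma\in\{\pm1\}^n$ and a hyperplane $W\subseteq\R^n$ through the origin such that $u^\intercal Su\geq\delta\,u^\intercal Qu$ for all $u\in W$.
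\end{assumption}

When both hold, we call \eqref{eq:sdp} \emph{$\delta$-exact with solution $\sigma$}. In this case $\sigma\notin W$, so $S\succeq0$ and $\ker S=\R\sigma$. Thus strict complementarity holds and $\sigma\sigma^\intercal$ is the unique primal solution. Neither $\sigma$ nor $W$ is given to the algorithm.

Assumption~\ref{as:dd} covers the Laplacian of any signed graph, after adding $I$. Assumption~\ref{as:sc} measures the gap of $S$ against $Q$ rather than against the identity. This matters because a monotone adversary can increase the ratio of the extreme nonzero eigenvalues of $S$ by a polynomial factor, but cannot decrease $\delta$.

\subsection{Overview and outline of the paper}
\begin{itemize}
\item In Section~\ref{sec:reform}, we associate a positive definite matrix $Y(\gamma)$ with each positive weight vector $\gamma$. We show that if $\diag Y(\gamma)$ is within $\delta/8$ of $\one$ in every coordinate, then $\gamma$ yields a certificate of strict complementarity and a strongly convex problem of condition number $5/\delta$. Its minimizer has the signs $\pm\sigma$ (Theorem~\ref{thm:reform}).
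\item In Section~\ref{sec:balance}, we compute such weights in $\tilde O(\delta^{-2})$ iterations (Theorem~\ref{thm:balance}). The gradients are only available through sketches, whose errors are too large for the iterates to converge. We absorb these errors into a threshold that rises slowly during the run.
\item In Section~\ref{sec:solve}, we conclude that a $\delta$-exact SDP with $m$ nonzero entries is solved exactly in time $\tilde O(m\delta^{-5})$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:sdd}).
\item In Section~\ref{sec:models}, we apply this to three semirandom models (Theorem~\ref{thm:models}). Corollary~\ref{cor:sbm} answers the question above.
\item Section~\ref{sec:limits} states what remains open.
\end{itemize}

\subsection{Related work}

\paragraph{Robust recovery via SDPs.}
Feige and Kilian~\cite{FK}, building on Boppana~\cite{Bop}, showed that an SDP solves the semirandom bisection problem within a constant factor of the threshold. The sharp constant is due to Hajek, Wu and Xu~\cite{HWX} and Bandeira~\cite{Ban}. For the censored model see~\cite{ABBS,HWX2,Ban}. The matrix $S$ is the dual certificate used in~\cite{HWX,Ban}, and our estimates on the random graph follow those papers. McRae et al.~\cite{MABB} show that low-rank factorizations have benign landscapes near the threshold, also under monotone changes. That does not by itself give a nearly-linear running time.

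\paragraph{Fast algorithms in semirandom models.}
The closest results are the following two. Bhaskara et al.~\cite{BJK} prove exact recovery by unnormalized spectral bisection for restricted classes of adversaries. Cohen-Addad et al.~\cite{CDLM} give an almost-linear-time constant-factor approximation for balanced cut in a semirandom model. Neither gives exact recovery against the full Feige--Kilian adversary. Fast semirandom algorithms are also known for matrix completion~\cite{CG} and sparse recovery~\cite{KLLST}, where one reweights the observations to undo the adversary. We do not reweight edges.

\paragraph{First-order methods (FOMs) for SDPs.}
Interior point methods solve \eqref{eq:sdp} to high accuracy, but work with dense $n\times n$ matrices~\cite{JKLPS}. Multiplicative-weights methods have nearly linear cost per iteration and an iteration count polynomial in $1/\epsilon$, where $\epsilon$ is the relative error~\cite{AK,ALO,LP}. Relative error $\epsilon$ controls only the fraction of misclassified vertices, so these guarantees give exact recovery only for polynomially small $\epsilon$. Under strict complementarity, splitting methods converge linearly near the solution, with instance-dependent constants~\cite{KJY,Jia}.

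Several ingredients of Section~\ref{sec:balance} are borrowed. Sketching the diagonal of a matrix function goes back to Arora and Kale~\cite{AK}. Truncated and thresholded gradients for packing SDPs are used by Allen-Zhu, Lee and Orecchia~\cite{ALO}, and Schatten-norm potentials by Jambulapati, Li and Tian~\cite{JLT}. Lindsey~\cite{Lin} treats the regularized Max-Cut dual as a noncommutative matrix scaling problem. The new points are the coordinatewise guarantee of Theorem~\ref{thm:balance} and the fact that it suffices for an exact answer.

\subsection{Notation}
Logarithms are natural, $\ell:=\log N$, and $\tilde O$ hides powers of $\ell$. We write $x\circ y$ for the entrywise product, apply scalar functions to vectors entrywise, and set $t_+:=\max(t,0)$. For a symmetric matrix $M$ we abbreviate $M[u]:=u^\intercal Mu$, and we let $\norm{u}_Q:=Q[u]^{1/2}$. The symbol $\Gamma$ always denotes $\Diag(\gamma)$.

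\section{Strongly convex reformulations of $\delta$-exact SDPs}\label{sec:reform}

\subsection{Definitions}
Fix the even integer $r:=2\lceil30\ell/\delta\rceil$. Then $60\ell/\delta\leq r\leq N^2$. For $\gamma\geq0$, let $\kappa_1\geq\dots\geq\kappa_n\geq0$ be the eigenvalues of $Q^{-1/2}\Gamma Q^{-1/2}$, and define
\[
Y(\gamma):=Q^{-1}(\Gamma Q^{-1})^{r-1},\qquad y(\gamma):=\diag Y(\gamma).
\]
If $\gamma>0$, there is a basis $u_1,\dots,u_n$ with $u_i^\intercal\Gamma u_j=1$ for $i=j$, $u_i^\intercal\Gamma u_j=0$ for $i\ne j$, and $Qu_j=\kappa_j^{-1}\Gamma u_j$. In this basis,
\begin{equation}\label{eq:Y}
Y(\gamma)=\sum_{j=1}^n\kappa_j^r\,u_ju_j^\intercal .
\end{equation}
The vector $\gamma/\kappa_1$ is dual feasible. We denote its slack matrix and the associated hyperplane by
\[
H:=Q-\Gamma/\kappa_1\succeq0,\qquad W_\gamma:=\operatorname{span}(u_2,\dots,u_n).
\]

\begin{definition}
A vector $\gamma>0$ is \emph{balanced} if $\norm{y(\gamma)-\one}_\infty\leq\delta/8$ and $\kappa_1^r\leq N^7$.
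\end{definition}

Balance does not refer to $\sigma$ or $\gamma^*$, and it asks only for accuracy of order $\delta$.

\subsection{Rescaling the solution}
We first show that exactness survives when the constraint $\diag(Y)=\one$ is perturbed in $\ell_\infty$. The perturbed dual solution may be far from $\gamma^*$, so a norm bound on the perturbation would not suffice.

\begin{lemma}\label{lem:rescale}
Suppose \eqref{eq:sdp} is $\delta$-exact with solution $\sigma$. Let $x\in\R^n$ satisfy $\sign(x)=\sigma$ and $|x_i^2-1|\leq\delta/8$ for all $i$, and set $S_x:=Q-\Diag\big((Qx)_i/x_i\big)$. Then $S_xx=0$, and for every $\gamma>0$ and $u\in\R^n$,
\[
S_x[u]\ \geq\ \frac{\delta}{2\kappa_1}\,\min_{t\in\R}\Gamma[u-tx].
\]
\end{lemma}
\begin{proof}
Conjugating by $\Diag(\sigma)$, we may assume $\sigma=\one$. Write $u=x\circ\varphi$. Expanding both sides shows that
\[
S_x[u]=\sum_{i<j}(-Q_{ij})\,x_ix_j\,(\varphi_i-\varphi_j)^2 .
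\]
Define $L_\pm[\varphi]:=\sum_{i<j}(\mp Q_{ij})_+(\varphi_i-\varphi_j)^2$. The case $x=\one$ of this identity reads $S=L_+-L_-$. Since $|x_ix_j-1|\leq\delta/8$,
\begin{equation}\label{eq:Sx}
S_x[u]\geq(1-\delta/8)L_+[\varphi]-(1+\delta/8)L_-[\varphi]=(1-\delta/8)S[\varphi]-(\delta/4)L_-[\varphi].
\end{equation}
Choose $t$ such that $\psi:=\varphi-t\one\in W$. Then $S[\varphi]=S[\psi]\geq\delta Q[\psi]$. Diagonal dominance gives $\gamma_i^*=\sum_jQ_{ij}\geq2\sum_{j\neq i}(Q_{ij})_+$. Hence
\[
L_-[\varphi]=L_-[\psi]\leq\Gamma^*[\psi]=Q[\psi]-S[\psi]\leq S[\varphi]/\delta .
\]
Substituting into \eqref{eq:Sx} gives $S_x[u]\geq\frac58S[\varphi]$. On the other hand, $\Gamma$ is diagonal and $\Gamma\preceq\kappa_1Q$, so
\[
\Gamma[u-tx]=\Gamma[x\circ\psi]\leq\tfrac98\Gamma[\psi]\leq\tfrac98\kappa_1Q[\psi]\leq\frac{9\kappa_1}{8\delta}S[\varphi].
\]
The claim follows because $5/9\geq1/2$.
\end{proof}

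\subsection{A strongly convex reformulation from balanced weights}

\begin{theorem}\label{thm:reform}
Suppose \eqref{eq:sdp} is $\delta$-exact with solution $\sigma$ and that $\gamma$ is balanced. Then the following hold.
\begin{enumerate}
\item[(a)] $Hu_1=0$ and $\frac\delta5Q[u]\leq H[u]\leq Q[u]$ for all $u\in W_\gamma$. Thus, for any $u^0\in\R^n$, the problem
\begin{equation}\label{eq:qp}
\min\{H[u]:\ u\in u^0+W_\gamma\}
\end{equation}
is strongly convex, with condition number at most $5/\delta$ in $\norm{\cdot}_Q$, and its minimizer is a multiple of $u_1$.
\item[(b)] $\sign(u_1)=\pm\sigma$.
\item[(c)] $\sigma_i\sigma_jY(\gamma)_{ij}\geq1/2$ for all $i,j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $Y=Y(\gamma)$ and $y=y(\gamma)$, and put $x:=\sigma\circ\sqrt y$ and $t_j:=\kappa_1/\kappa_j-1\geq0$. The matrix $H-S_x$ is diagonal, and $Y$ and $xx^\intercal$ have the same diagonal. Together with $S_xx=0$ and \eqref{eq:Y}, this gives
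\begin{equation}\label{eq:slack}
\ip{S_x,Y}+H[x]=\ip{H,Y}=\frac1{\kappa_1}\sum_{j\geq2}\kappa_j^r\,t_j .
\end{equation}
Next, set $a_j:=u_j^\intercal\Gamma x/\Gamma[x]^{1/2}$. Then $\sum_ja_j^2=1$ and $\min_t\Gamma[u_j-tx]=1-a_j^2$. By Lemma~\ref{lem:rescale},
\begin{equation}\label{eq:kyfan}
\ip{S_x,Y}\geq\frac\delta{2\kappa_1}\sum_{j=1}^n\kappa_j^r(1-a_j^2)\geq\frac\delta{2\kappa_1}\sum_{j\geq2}\kappa_j^r .
\end{equation}
Since $H[x]\geq0$ and $\kappa_j=\kappa_1/(1+t_j)$, the last two displays imply
\[
\sum_{j\geq2}\left(\frac\delta2-t_j\right)(1+t_j)^{-r}\leq0 .
\]
Every term of this sum is at least $-(1+\delta/2)^{1-r}$. If $t_2\leq\delta/4$, then the first term is at least $\frac\delta4(1+\delta/4)^{-r}$, and we obtain
\[
(1+\delta/5)^r\leq\left(\frac{1+\delta/2}{1+\delta/4}\right)^r\leq\frac{6n}\delta\leq6N^2 .
\]
This is impossible, as $(1+\delta/5)^r\geq e^{r\delta/6}\geq N^{10}$. Hence $t_j>\delta/4$ for all $j\geq2$. The basis $(u_j)$ diagonalizes both $H$ and $Q$, and $H[u_j]/Q[u_j]=t_j/(1+t_j)$. This proves (a).

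Using $1+\delta/4\geq e^{\delta/5}$ and $\kappa_1^{r-1}\leq N^7$, we now have
\[
\omega:=\sum_{j\geq2}\kappa_j^{r-1}\leq n\,\kappa_1^{r-1}(1+\delta/4)^{1-r}\leq N\cdot N^7\cdot N^{-11}=N^{-3}.
\]
By \eqref{eq:slack} and \eqref{eq:kyfan}, $H[x]\leq\ip{H,Y}\leq\omega$. Decompose $x=su_1+w$ with $s\in\R$ and $w\in W_\gamma$. By (a),
\[
\norm w_2^2\leq Q[w]\leq\frac5\delta H[w]=\frac5\delta H[x]\leq5N^{-2}.
\]
Since $x_i^2\geq7/8$ for all $i$, the vectors $su_1$ and $x$ have the same signs. This proves (b).

Finally, write $Y=vv^\intercal+Y'$ with $v:=\kappa_1^{r/2}u_1$. Then $Y'\succeq0$ and $\tr Y'\leq\ip{Q,Y'}=\omega$. It follows that $|Y'_{ij}|\leq\omega$ and $v_i^2\geq7/8-\omega$. By (b), $\sigma_i\sigma_jY_{ij}\geq|v_iv_j|-\omega\geq7/8-2\omega$, which proves (c).
\end{proof}

\begin{remark}
A gradient step for \eqref{eq:qp}, preconditioned by $Q$, is the map $u\mapsto u-Q^{-1}Hu=Q^{-1}\Gamma u/\kappa_1$. It preserves $u^0+W_\gamma$. Up to scaling, the first column of $Y(\gamma)$ is the result of $r-1$ such steps from $u^0=Q^{-1}e_1$. So (c) says that $O(\ell/\delta)$ steps on the strongly convex problem reveal $\sigma$. These steps require neither $\kappa_1$ nor $W_\gamma$.
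\end{remark}

\subsection{Comparison with the certificates of Wang and K{\i}l{\i}n\c{c}-Karzan}
The certificate in~\cite{WK} is a set that contains $\gamma^*$ and on which the slack matrix is positive definite on $W$. It is constructed as a Euclidean ball. In our application its radius would be $O(\log n)$, whereas $\norm{\gamma^*}_2$ has order at least $\sqrt n\log n$. Finding it would therefore require polynomially small relative error. Moreover, the resulting rate depends on the ordinary condition number of the slack matrix on $W$, which the adversary controls.

We drop the requirement that the certificate contain $\gamma^*$. Theorem~\ref{thm:reform} shows that $\gamma/\kappa_1$ is itself a strictly complementary dual solution of the SDP with the constraints $\diag(Y)=v\circ v$. The solution $vv^\intercal$ of that SDP has the same signs as $\sigma\sigma^\intercal$. The certificate can thus be a single point.

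\section{Algorithms for computing balanced weights}\label{sec:balance}

This section uses only Assumption~\ref{as:dd}. We work with the potential
\[
f(\gamma):=\frac1r\tr\big[(Q^{-1/2}\Gamma Q^{-1/2})^r\big]=\frac1r\sum_j\kappa_j^r .
\]
The next lemma collects its properties. The proof is in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:potential}
The function $f$ is convex, $\nabla f=y$, and $\gamma_i\leq N\kappa_1$ for all $\gamma\geq0$ and all $i$. For $\gamma>0$ and $y=y(\gamma)$, the following hold.
\begin{enumerate}
\item[(a)] For all $w\in\R^n$, $f(\gamma\circ e^w)\leq f(\gamma)+\frac1r\sum_i\gamma_iy_i(e^{rw_i}-1)$.
\item[(b)] If $\kappa_1^r\leq N^7$ and $|t|\leq1/r$, then $f(\gamma+te_i)\leq f(\gamma)+ty_i+N^{10}t^2$.
\item[(c)] If $\kappa_1^r\leq N^7$ and $y_i=\max_jy_j\geq1$, then $\gamma_i\geq N^{-7}$.
\end{enumerate}
\end{lemma}

\subsection{An FOM using an inexact diagonal oracle}

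Set
\[
\alpha:=\frac\delta{200\ell},\quad \xi:=\frac\delta{1000\ell},\quad B:=40\ell,\quad \eta:=\frac1{8rB},\quad c:=\alpha\eta,\quad T:=\left\lceil\frac{18\ell}c\right\rceil,\quad \lambda_t:=3c\xi t .
\]
Then $\alpha,\xi,\eta,c\leq1/100$, $cT\leq19\ell$, $\lambda_T\leq0.057\delta$, and $T=O(\ell^4/\delta^2)$.

We aim for $y(\gamma)\approx\beta(\gamma):=\one-\alpha\log\gamma$. The residual $g:=y-\beta$ is the gradient of $f(\gamma)-\one^\intercal\gamma$ plus a small entropic regularizer. We see $y$ only through an oracle that returns $\tilde y$ with
\begin{equation}\label{eq:oracle}
|\tilde y_i-y_i(\gamma)|\leq\frac\xi{5B}\,(y_i(\gamma)+1)\qquad\text{for all }i.
\end{equation}

\begin{algorithm}[ht]
\caption{Balance}\label{alg:balance}
\begin{enumerate}
\item Set $\gamma^0:=\one$.
\item For $t=0,\dots,T-1$:
\begin{enumerate}
\item Obtain $\tilde y$ satisfying \eqref{eq:oracle} at $\gamma^t$, and set $\tilde g_i:=\min(\tilde y_i-\beta_i(\gamma^t),\,2)$.
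\item Set $h_i:=\sign(\tilde g_i)\,(|\tilde g_i|-\lambda_t-2\xi)_+$ and $\gamma^{t+1}:=\gamma^t\circ e^{-\eta h}$.
\end{enumerate}
\item Output $\gamma^T$.
\end{enumerate}
\end{algorithm}

Given the noise in \eqref{eq:oracle}, we do not try to show convergence to a fixed point. Instead, we compare the iterate with all $z\geq0$ at once, using
\[
\Psi_z(\gamma):=f(\gamma)-f(z)-\ip{\beta(\gamma),\gamma-z}.
\]
By convexity, $\Psi_z(\gamma)\leq\ip{g,\gamma-z}$. We will maintain the invariant
\begin{equation}\tag{$\mathrm I_t$}\label{eq:inv}
\Psi_z(\gamma^t)\leq\lambda_t\norm{\gamma^t-z}_1+(1-c)^tN^4\qquad\text{for all }z\geq0 .
\end{equation}
The noise goes into the first term, and the second term decays geometrically. At the end, testing against $z$ close to $\gamma^T$ will bound individual coordinates of $g$.

\begin{lemma}\label{lem:bounded}
The invariant holds for $t=0$. If $t\leq T$ and \eqref{eq:inv} holds, then at $\gamma^t$ we have $\kappa_1<2$, $\kappa_1^r\leq N^7$, and $0\leq\beta_i\leq B$ for all $i$.
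\end{lemma}
\begin{proof}
We have $f(\one)\leq n$ and $\one^\intercal z\leq N^2\kappa_1(z)$. Therefore
\[
\Psi_z(\one)\leq\one^\intercal z-f(z)\leq\max_{\kappa\geq0}\left(N^2\kappa-\kappa^r/r\right)\leq N^4 .
\]
Now take $z=0$ in \eqref{eq:inv}. Since $-s\log s\leq1$ for $s>0$, we get
\[
\kappa_1^r/r\leq f(\gamma^t)\leq2\cdot\one^\intercal\gamma^t+\alpha n+N^4\leq2N^2\kappa_1+2N^4 .
\]
Recall that $r\leq N^2$. If $\kappa_1\geq2$, then $2^{r-1}\leq\kappa_1^{r-1}\leq2N^6$, contradicting $r\geq60\ell$. So $\kappa_1<2$, and the same display gives $\kappa_1^r\leq N^7$. It follows that $\gamma_i^t\leq2N$ and $\beta_i\geq0$. Finally, $h_i\leq2$ in every iteration, so $\beta_i\leq1+2cT\leq B$.
\end{proof}

\begin{lemma}\label{lem:step}
If $t<T$ and \eqref{eq:inv} holds, then $(\mathrm I_{t+1})$ holds.
\end{lemma}
\begin{proof}
Write $\gamma=\gamma^t$, $\gamma'=\gamma^{t+1}$ and $\lambda=\lambda_t$. Evaluate $y,\beta,g$ at $\gamma$, and set $\bar g_i:=\min(g_i,2)$. By Lemma~\ref{lem:bounded}, $|\bar g_i|\leq B$.

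\emph{The step direction.} We claim that $|\tilde g_i-\bar g_i|\leq\xi$. If $y_i\leq4B$, this follows directly from \eqref{eq:oracle}. Otherwise $y_i$ and $\tilde y_i$ both exceed $B+2$, and $\tilde g_i=\bar g_i=2$. The claim has two consequences:
\begin{itemize}
\item If $h_i\neq0$, then $h_i$ has the sign of $g_i$, and $|g_i|\geq|\bar g_i|\geq|h_i|+\lambda+\xi$. In particular $|h_i|\leq B$.
\item For all $i$, $|\bar g_i-h_i|\leq\lambda+3\xi$. In particular $1\leq h_i\leq2$ whenever $g_i>2$.
\end{itemize}
Define $P:=\sum_i\gamma_i|h_i|(|g_i|-\lambda)\geq0$. These two facts give
\begin{equation}\label{eq:P}
\sum_i\gamma_ih_i^2\leq P,\qquad \xi\sum_i\gamma_i|h_i|\leq P,\qquad \sum_i\gamma_i(g_i-\bar g_i)\leq P .
\end{equation}
Since $y_i\leq(g_i-\bar g_i)+2+B$, they also give $\sum_i\gamma_iy_ih_i^2\leq4P+(B+2)P\leq2BP$.

\emph{The change in $\Psi_z$.} We have $\beta(\gamma')=\beta+ch$, so
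\[
\Psi_z(\gamma')-\Psi_z(\gamma)=\big[f(\gamma')-f(\gamma)\big]-\ip{\beta,\gamma'-\gamma}-c\ip{h,\gamma'-\gamma}-c\ip{h,\gamma-z}.
\]
Recall that $0\leq e^s-1-s\leq s^2$ for $|s|\leq1$, and note that $r\eta|h_i|\leq1$. Using Lemma~\ref{lem:potential}(a), $\beta\geq0$, and $|\gamma_i'-\gamma_i|\leq2\eta\gamma_i|h_i|$, we bound the first three terms by
\begin{align*}
f(\gamma')-f(\gamma)&\leq-\eta\sum_i\gamma_iy_ih_i+2rB\eta^2P,\\
-\ip{\beta,\gamma'-\gamma}&\leq\eta\sum_i\gamma_i\beta_ih_i,\qquad\quad -c\ip{h,\gamma'-\gamma}\leq2c\eta P .
\end{align*}
The two sums on the right combine to
\[
-\eta\sum_i\gamma_ig_ih_i=-\eta P-\lambda\eta\sum_i\gamma_i|h_i|\leq-\eta P-\lambda\norm{\gamma'-\gamma}_1+\eta^2P .
\]
For the fourth term, $z\geq0$ and $g\geq\bar g$ imply
\[
\Psi_z(\gamma)\leq\ip{g,\gamma-z}\leq\ip{\bar g,\gamma-z}+\ip{g-\bar g,\gamma}\leq\ip{h,\gamma-z}+(\lambda+3\xi)\norm{\gamma-z}_1+P .
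\]
Adding these bounds, and using $c=\alpha\eta$ and $2rB\eta+2c+\eta+\alpha\leq1/2$, we obtain
\[
\Psi_z(\gamma')\leq(1-c)\Psi_z(\gamma)+c(\lambda+3\xi)\norm{\gamma-z}_1-\lambda\norm{\gamma'-\gamma}_1-\frac{\eta P}2 .
\]

\emph{Raising the threshold.} Insert \eqref{eq:inv}, and recall that $\lambda_{t+1}=\lambda+3c\xi$. By the triangle inequality,
\[
\Psi_z(\gamma')\leq(1-c)^{t+1}N^4+\lambda_{t+1}\norm{\gamma'-z}_1+3c\xi\norm{\gamma'-\gamma}_1-\frac{\eta P}2 .
\]
By \eqref{eq:P}, $3c\xi\norm{\gamma'-\gamma}_1\leq6c\eta P\leq\eta P/2$. This proves $(\mathrm I_{t+1})$.
\end{proof}

\begin{theorem}\label{thm:balance}
Under Assumption~\ref{as:dd}, the output of Algorithm~\ref{alg:balance} is balanced.
\end{theorem}
\begin{proof}
Let $\gamma=\gamma^T$. By Lemmas~\ref{lem:bounded} and~\ref{lem:step}, $(\mathrm I_T)$ holds and $\kappa_1^r\leq N^7$. Also, $(1-c)^TN^4\leq N^{-14}$. Take $z=\gamma+se_i$ with $|s|=N^{-12}$. By Lemma~\ref{lem:potential}(b), $\Psi_z(\gamma)\geq-sg_i-N^{10}s^2$. Hence, whenever $z\geq0$,
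\[
-\sign(s)\,g_i\leq\lambda_T+2N^{-2}\leq0.06\,\delta .
\]
A positive $s$ is always allowed. Since $\gamma_i\leq2N$, every $i$ satisfies
\[
y_i=g_i+1-\alpha\log\gamma_i\geq1-0.06\,\delta-2\alpha\ell\geq1-\delta/8 .
\]
For the upper bound, let $i$ maximize $y_i$, and suppose $y_i\geq1$. By Lemma~\ref{lem:potential}(c), $\gamma_i\geq N^{-7}$, so a negative $s$ is allowed for this $i$. We conclude that $y_i\leq1+0.06\,\delta+7\alpha\ell\leq1+\delta/8$.
\end{proof}

\subsection{Approximating the diagonal}

By a \emph{solve} we mean a procedure that, given $b\in\R^n$, returns $\tilde x$ with
\[
\norm{\tilde x-Q^{-1}b}_Q\leq N^{-21}\norm{Q^{-1}b}_Q .
\]
Since $r$ is even, $Y(\gamma)=VV^\intercal$ for $V:=(Q^{-1}\Gamma)^{r/2-1}Q^{-1}\Gamma^{1/2}$. The diagonal of $Y(\gamma)$ consists of the squared row norms of $V$, and these can be sketched. The proof of the next lemma is in Appendix~\ref{sec:deferred}.

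\begin{lemma}\label{lem:sketch}
Suppose $\gamma>0$ satisfies $\kappa_1<2$ and $\kappa_1^r\leq N^7$.
\begin{enumerate}
\item[(a)] With $r$ solves, one can compute $Y(\gamma)e_1$ up to an error of $N^{-10}$ in each entry.
\item[(b)] With $O(\ell^6/\delta^3)$ solves, one can compute $\tilde y$ that satisfies \eqref{eq:oracle} with probability at least $1-N^{-2}/T$.
\end{enumerate}
In both cases there are $O(n)$ further operations per solve.
\end{lemma}

\section{Solving $\delta$-exact SDPs}\label{sec:solve}

We now combine the two previous sections. Running times count operations on real numbers.

\begin{algorithm}[ht]
\caption{CertCut}\label{alg:certcut}
Given $Q$, $\delta$ and $N$:
\begin{enumerate}
\item Compute $\gamma$ by Algorithm~\ref{alg:balance}, using the oracle of Lemma~\ref{lem:sketch}(b).
\item Compute $\tilde x\approx Y(\gamma)e_1$ by Lemma~\ref{lem:sketch}(a), and output $\sign(\tilde x)$.
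\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
Suppose \eqref{eq:sdp} is $\delta$-exact with solution $\sigma$. With probability at least $1-N^{-2}$, CertCut outputs $\pm\sigma$. It uses $O(\ell^{10}/\delta^5)$ solves and $O(n\ell^{10}/\delta^5)$ further operations.
\end{theorem}
\begin{proof}
As long as all previous oracle calls have succeeded, Lemmas~\ref{lem:bounded} and~\ref{lem:step} show that the current iterate meets the hypotheses of Lemma~\ref{lem:sketch}. By a union bound, all $T$ calls succeed with probability at least $1-N^{-2}$. In that event, $\gamma$ is balanced by Theorem~\ref{thm:balance}. Theorem~\ref{thm:reform}(c) then gives $\sign(\tilde x)=\sigma_1\sigma$. The number of solves is $T\cdot O(\ell^6/\delta^3)+r$.
\end{proof}

Spielman and Teng~\cite{ST} solve any symmetric diagonally dominant system with $m$ nonzero entries, to relative error $\zeta$ in the energy norm, in expected time $m\log^{O(1)}(n)\log(1/\zeta)$. Restarting slow runs turns this into a high-probability bound. We obtain the following.

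\begin{corollary}\label{cor:sdd}
If \eqref{eq:sdp} is $\delta$-exact and $Q$ has $m$ nonzero entries, then its solution can be found exactly in time $m\,\delta^{-5}\log^{O(1)}N$, with probability at least $1-1/N$.
\end{corollary}

\section{Exact recovery in semirandom models}\label{sec:models}

We treat three models together. In each, the input is a simple graph with edge signs $s_{ij}\in\{\pm1\}$. An edge \emph{agrees} with $\sigma$ if $s_{ij}=\sigma_i\sigma_j$, and \emph{disagrees} otherwise. The numbers $\Delta_+>\Delta_-\geq0$ are the nominal agreeing and disagreeing degrees.
\begin{itemize}
\item \emph{Bisection.} This is the block model of the introduction, with $\one^\intercal\sigma=0$ and $p>q$. All signs are $+1$, and $(\Delta_+,\Delta_-)=(np/2,\,nq/2)$.
\item \emph{Planted Max-Cut.} This is the same model with $p<q$. All signs are $-1$, and $(\Delta_+,\Delta_-)=(nq/2,\,np/2)$.
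\item \emph{Censored block model.} Here $\sigma$ is arbitrary. Independently, each pair is an agreeing edge with probability $p(1-\theta)$, a disagreeing edge with probability $p\theta$, and a non-edge otherwise, where $\theta<1/2$. We set $(\Delta_+,\Delta_-)=(np(1-\theta),\,np\theta)$.
\end{itemize}
Let $G_0$ be the random graph. A \emph{monotone modification} $G$ of $G_0$ is obtained by deleting disagreeing edges and adding agreeing edges. In the first two models, added edges carry the common sign.

Let $U$ be a known bound with $\Delta_+\leq U\leq n$. We run CertCut on
\[
Q(G):=\sum_{\{i,j\}\in G}(e_i-s_{ij}e_j)(e_i-s_{ij}e_j)^\intercal+\tau\,\one\one^\intercal+(\tau n+1)I,
\]
where $\tau:=2U/n$ for bisection and $\tau:=0$ otherwise. This matrix satisfies Assumption~\ref{as:dd} whenever $N\geq 7n$.

Write $d_i^+$ and $d_i^-$ for the numbers of agreeing and disagreeing edges at $i$. The following Chernoff estimate is proved in Appendix~\ref{sec:deferred}.

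\begin{lemma}\label{lem:margin}
Fix $\epsilon\in(0,1]$ and suppose $R:=(\sqrt{\Delta_+}-\sqrt{\Delta_-})^2\geq(1+\epsilon)\log n$. Set $\mu:=(\epsilon/20)^2\sqrt{\Delta_+R}$. With probability $1-o(1)$, every vertex of $G_0$ satisfies $d_i^+-d_i^-\geq\mu$ and $d_i^-\leq6\Delta_+$.
\end{lemma}

\begin{theorem}\label{thm:models}
Fix $\epsilon\in(0,1]$. In any of the three models, suppose that
\[
\big(\sqrt{\Delta_+}-\sqrt{\Delta_-}\big)^2\geq(1+\epsilon)\log n,\qquad 0<\delta\leq\frac{\epsilon^2(\Delta_+-\Delta_-)}{25000\,U}.
\]
With probability $1-o(1)$ over $G_0$, the following holds for every monotone modification $G$. The SDP with cost $Q(G)$ is $\delta$-exact with solution $\sigma$. Moreover, if $G$ has $m$ edges, then CertCut outputs $\pm\sigma$ with probability at least $1-1/n$ in time $(n+m)\,\delta^{-5}\log^{O(1)}(n/\delta)$.
\end{theorem}
\begin{proof}
\emph{The random graph.} Let $A$ be the signed adjacency matrix. Since $\tau\one^\intercal\sigma=0$, a direct computation gives
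\[
\gamma_i^*=2d_i^-+\tau n+1,\qquad S=\Diag(d^+-d^-)-A+\tau\one\one^\intercal .
\]
For $G_0$, the matrix $\E A$ equals
\[
\pm\Big(\tfrac{p+q}2\one\one^\intercal+\tfrac{p-q}2\sigma\sigma^\intercal-pI\Big)
\]
in the first two models, with the plus sign for bisection. It equals $p(1-2\theta)(\sigma\sigma^\intercal-I)$ in the third. For bisection, $\tau\geq p\geq(p+q)/2$. So in every case $\tau\one\one^\intercal-\E A\succeq-I$ on $W:=\sigma^\perp$.

We use the following bound~\cite[Theorem 5.2]{LR}. If a graph has independent edges with probabilities at most $d/n$, where $d\geq\log n$, then its adjacency matrix is within $O(\sqrt d)$ of its mean in spectral norm with probability at least $1-1/n$. Applying this separately to the agreeing and the disagreeing edges gives $\norm{A-\E A}_2=O(\sqrt{\Delta_+})$. This is $o(\mu)$, because $R\to\infty$. By Lemma~\ref{lem:margin}, with probability $1-o(1)$,
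\begin{equation}\label{eq:gap}
S\succeq\frac\mu2I\ \text{ on }W,\qquad \Gamma^*\preceq15\,U\,I .
\end{equation}

\emph{The adversary.} Adding an agreeing edge increases $S$ by $(e_i-s_{ij}e_j)(e_i-s_{ij}e_j)^\intercal$ and leaves $\gamma^*$ unchanged. Deleting a disagreeing edge increases $S$ by $(e_i+s_{ij}e_j)(e_i+s_{ij}e_j)^\intercal$ and decreases $\gamma^*$. Hence \eqref{eq:gap} holds for every monotone modification. On $W$, it follows that
\[
Q=S+\Gamma^*\preceq\Big(1+\frac{30U}\mu\Big)S\preceq\frac{31U}\mu S .
\]
Since $\mu\geq\epsilon^2(\Delta_+-\Delta_-)/800$, Assumption~\ref{as:sc} holds with the stated $\delta$.

\emph{The solves.} If $\tau=0$, then $Q(G)$ is sparse and Corollary~\ref{cor:sdd} applies. For bisection, $\one$ is an eigenvector of both $Q(G)$ and the sparse diagonally dominant matrix $Q':=Q(G)-\tau\one\one^\intercal$, and the two matrices agree on $\one^\perp$. We therefore solve exactly along $\one$. On $\one^\perp$, we apply the solver of~\cite{ST} to $Q'$ and project its output onto $\one^\perp$, which does not increase the error. The claim now follows from Theorem~\ref{thm:main} with $N=\max(7n,1/\delta,1000)$.
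\end{proof}

\begin{corollary}\label{cor:sbm}
Fix $a,b\geq0$ with $|\sqrt a-\sqrt b|>\sqrt2$, and let $p=a\log n/n$ and $q=b\log n/n$. In the semirandom block model with two equal communities, $\pm\sigma$ can be recovered with probability $1-o(1)$ in time $(n+m)\log^{O(1)}n$. The algorithm needs to know only which of $a$ and $b$ is larger. The same running time is attained in the semirandom censored model with $p=a\log n/n$ and fixed $\theta$, whenever $a(\sqrt{1-\theta}-\sqrt\theta)^2>1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:models} with $U=\log^2n$ and $\delta=1/\log^2n$. Its hypotheses hold for some fixed $\epsilon>0$ and all large $n$.
\end{proof}

The constants in Corollary~\ref{cor:sbm} are optimal. Below them, exact recovery is impossible even without an adversary~\cite{ABH,MNS,HWX2}.

\section{Conclusions, limitations and future directions}\label{sec:limits}

For two equal communities at the exact recovery threshold, robustness to a monotone adversary costs only a polylogarithmic factor in running time. The method has the following limitations.

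\paragraph{Dense graphs with $p/q\to1$.}
When the parameters are known, the running time in Theorem~\ref{thm:models} is $\tilde O(n+m)\cdot(\Delta_+/(\Delta_+-\Delta_-))^5$. This is nearly linear whenever $\Delta_+$ is polylogarithmic, and at every density if $\Delta_-/\Delta_+$ is bounded away from one. It is not nearly linear when the degrees are polynomially large and the model is close to its threshold. We leave that regime open.

\paragraph{More communities.}
The robust relaxations for three or more communities include entrywise inequalities on $Y$. Lemma~\ref{lem:rescale} handles only perturbations of the diagonal, and we have no analogue for these constraints.

\paragraph{Polylogarithmic factors.}
We have not optimized the factor $\ell^{10}/\delta^5$, and we make no claim about practical performance.

\begin{thebibliography}{99}\small
\bibitem{ABBS} E.~Abbe, A.~S. Bandeira, A.~Bracher, and A.~Singer. Decoding binary node labels from censored edge measurements: Phase transition and efficient recovery. \emph{IEEE Trans.\ Netw.\ Sci.\ Eng.}, 2014.
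\bibitem{ABH} E.~Abbe, A.~S. Bandeira, and G.~Hall. Exact recovery in the stochastic block model. \emph{IEEE Trans.\ Inform.\ Theory}, 2016.
\bibitem{AS} E.~Abbe and C.~Sandon. Community detection in general stochastic block models: Fundamental limits and efficient algorithms for recovery. In \emph{FOCS}, 2015.
\bibitem{Ach} D.~Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. \emph{J.\ Comput.\ System Sci.}, 2003.
\bibitem{ALO} Z.~Allen-Zhu, Y.~T. Lee, and L.~Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. In \emph{SODA}, 2016.
\bibitem{AK} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. In \emph{STOC}, 2007.
\bibitem{Ban} A.~S. Bandeira. Random Laplacian matrices and convex relaxations. \emph{Found.\ Comput.\ Math.}, 2018.
\bibitem{BJK} A.~Bhaskara, A.~V. Jha, M.~Kapralov, N.~S. Manoj, D.~Mazzali, and W.~Wrzos-Kaminska. On the robustness of spectral algorithms for semirandom stochastic block models. In \emph{NeurIPS}, 2024.
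\bibitem{BS} A.~Blum and J.~Spencer. Coloring random and semi-random $k$-colorable graphs. \emph{J.\ Algorithms}, 1995.
\bibitem{Bop} R.~B. Boppana. Eigenvalues and graph bisection: An average-case analysis. In \emph{FOCS}, 1987.
\bibitem{CG} Y.~Cheng and R.~Ge. Non-convex matrix completion against a semi-random adversary. In \emph{COLT}, 2018.
\bibitem{CDLM} V.~Cohen-Addad, T.~d'Orsi, S.~Lattanzi, and A.~Mousavifar. A near-linear time approximation algorithm for beyond-worst-case graph clustering. In \emph{ICML}, 2024.
\bibitem{FK} U.~Feige and J.~Kilian. Heuristics for semirandom graph problems. \emph{J.\ Comput.\ System Sci.}, 2001.
\bibitem{HWX} B.~Hajek, Y.~Wu, and J.~Xu. Achieving exact cluster recovery threshold via semidefinite programming. \emph{IEEE Trans.\ Inform.\ Theory}, 2016.
\bibitem{HWX2} B.~Hajek, Y.~Wu, and J.~Xu. Achieving exact cluster recovery threshold via semidefinite programming: Extensions. \emph{IEEE Trans.\ Inform.\ Theory}, 2016.
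\bibitem{JLT} A.~Jambulapati, J.~Li, and K.~Tian. Robust sub-Gaussian principal component analysis and width-independent Schatten packing. In \emph{NeurIPS}, 2020.
\bibitem{JKLPS} H.~Jiang, T.~Kathuria, Y.~T. Lee, S.~Padmanabhan, and Z.~Song. A faster interior point method for semidefinite programming. In \emph{FOCS}, 2020.
\bibitem{Jia} X.~Jiang. Local linear convergence of the primal-dual hybrid gradient algorithm for semidefinite programming. arXiv:2607.08035, 2026.
\bibitem{KJY} S.~Kang, X.~Jiang, and H.~Yang. Local linear convergence of the alternating direction method of multipliers for semidefinite programming under strict complementarity. arXiv:2503.20142, 2025.
\bibitem{KLLST} J.~Kelner, J.~Li, A.~Liu, A.~Sidford, and K.~Tian. Semi-random sparse recovery in nearly-linear time. In \emph{COLT}, 2023.
\bibitem{LP} Y.~T. Lee and S.~Padmanabhan. An $\tilde O(m/\varepsilon^{3.5})$-cost algorithm for semidefinite programs with diagonal constraints. In \emph{COLT}, 2020.
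\bibitem{LR} J.~Lei and A.~Rinaldo. Consistency of spectral clustering in stochastic block models. \emph{Ann.\ Statist.}, 2015.
\bibitem{LT} E.~H. Lieb and W.~E. Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In \emph{Studies in Mathematical Physics}, Princeton University Press, 1976.
\bibitem{Lin} M.~Lindsey. Fast randomized entropically regularized semidefinite programming. Preprint, 2023.
\bibitem{MABB} A.~D. McRae, P.~Abdalla, A.~S. Bandeira, and N.~Boumal. Nonconvex landscapes for $\mathbb Z_2$ synchronization and graph clustering are benign near exact recovery thresholds. \emph{Inf.\ Inference}, 2025.
\bibitem{MNS} E.~Mossel, J.~Neeman, and A.~Sly. Consistency thresholds for the planted bisection model. In \emph{STOC}, 2015.
\bibitem{ST} D.~A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J.\ Matrix Anal.\ Appl.}, 2014.
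\bibitem{WK} A.~L. Wang and F.~K{\i}l{\i}n\c{c}-Karzan. Accelerated first-order methods for a class of semidefinite programs. arXiv:2206.00224, 2022.
\bibitem{WZS} P.~Wang, Z.~Zhou, and A.~M.-C. So. A nearly-linear time algorithm for exact community recovery in stochastic block model. In \emph{ICML}, 2020.
\end{thebibliography}

\appendix
\section{Deferred proofs}\label{sec:deferred}

Throughout, $\bar\kappa:=\max(\kappa_1,1)$.

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Let $M:=Q^{-1/2}\Gamma Q^{-1/2}$ and $a_i:=Q^{-1/2}e_i$, so that $\norm{a_i}_2\leq1$. The matrix $M$ is linear in $\gamma$, and $\tr M^r$ is convex in $M$ because $r$ is even. Differentiating gives $\partial_if=a_i^\intercal M^{r-1}a_i=y_i$. From $\Gamma\preceq\kappa_1Q$ we get $\gamma_i\leq N\kappa_1$.

(a) Let $K:=\Gamma^{1/2}Q^{-1}\Gamma^{1/2}$ and $D:=\Diag(e^w)$. Then $K^r=\Gamma^{1/2}Y(\gamma)\Gamma^{1/2}$, so $(K^r)_{ii}=\gamma_iy_i$ and $rf(\gamma)=\sum_i\gamma_iy_i$. The Lieb--Thirring inequality~\cite{LT} states that $\tr[(D^{1/2}KD^{1/2})^r]\leq\tr[D^rK^r]$ for $D,K\succeq0$ and $r\geq1$. Hence $rf(\gamma\circ e^w)\leq\sum_ie^{rw_i}\gamma_iy_i$.

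(b) Let $M_t:=M+ta_ia_i^\intercal$. The second derivative of $t\mapsto f(\gamma+te_i)$ is
\[
\sum_{j=0}^{r-2}(a_i^\intercal M_t^ja_i)(a_i^\intercal M_t^{r-2-j}a_i)\leq r\norm{M_t}_2^{r-2}\leq r\,\bar\kappa^r(1+1/r)^r\leq eN^9 .
\]
The claim follows from Taylor's theorem.

(c) We have $QY(\gamma)=\Gamma Q^{-1/2}M^{r-2}Q^{-1/2}$. Therefore $(QY(\gamma))_{ii}\leq\gamma_i\bar\kappa^r\leq\gamma_iN^7$. On the other hand, $|Y(\gamma)_{ij}|\leq\sqrt{y_iy_j}\leq y_i$ for all $j$. By diagonal dominance,
\[
(QY(\gamma))_{ii}\geq\Big(Q_{ii}-\sum_{j\neq i}|Q_{ij}|\Big)y_i\geq1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Consider the sequence $x_1=Q^{-1}b$, $x_{j+1}=Q^{-1}\Gamma x_j$. Let $\tilde x_j$ be the same sequence computed with solves, and put $\zeta:=N^{-21}$. The operator $Q^{-1}\Gamma$ has norm $\kappa_1$ with respect to $\norm\cdot_Q$, and $\norm{Q^{-1}b}_Q\leq\norm b_2$. By induction,
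\[
\norm{\tilde x_j-x_j}_Q\leq\big((1+\zeta)^j-1\big)\,\bar\kappa^{j-1}\norm b_2 .
\]
If $j\leq r$ and $\norm b_2\leq2N$, the right side is at most $2r\zeta\cdot N^7\cdot2N\leq N^{-10}$. Since $Q\succeq I$, this also bounds the error in each entry. Taking $b=e_1$ and $j=r$ proves (a).

For (b), let $\xi_0:=\xi/(5B)$, and note that $\xi_0\geq N^{-4}$. Let $Z$ be uniform in $\{\pm1\}^{n\times k}$ and set $\hat y_i:=\norm{e_i^\intercal VZ}_2^2/k$. By~\cite{Ach}, for each $i$,
\[
\Pr\big(|\hat y_i-y_i|>\xi_0y_i/2\big)\leq2\exp(-k\xi_0^2/48).
\]
As $T\leq N^{O(1)}$, some $k=O(\ell/\xi_0^2)=O(\ell^5/\delta^2)$ makes this at most $N^{-3}/T$.

Each column of $VZ$ has the form $x_{r/2}$ above, with $b=\Gamma^{1/2}z$ for a sign vector $z$. Since $\gamma_i\leq2N$, we have $\norm b_2\leq2N$. So $kr/2$ solves give every entry of $VZ$ to within $N^{-10}$. Let $\tilde y$ be the estimate computed from these entries. Then $|\sqrt{\tilde y_i}-\sqrt{\hat y_i}|\leq N^{-10}$. When $|\hat y_i-y_i|\leq\xi_0y_i/2$, this gives
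\[
|\tilde y_i-\hat y_i|\leq2N^{-10}(y_i+1)\leq\xi_0(y_i+1)/2,
\]
and \eqref{eq:oracle} follows. A union bound over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:margin}]
In all three models, $\E d_i^+\geq\Delta_+-1$ and $\E d_i^-\leq\Delta_-$. The pairs containing $i$ are independent, so for $w\in(0,1]$,
\[
\E\,w^{d_i^+-d_i^-}\leq\exp\big(1+\Delta_+(w-1)+\Delta_-(1/w-1)\big).
\]
Let $\epsilon':=\epsilon/20$, $\rho:=\sqrt{\Delta_-/\Delta_+}$ and $w:=\max(\rho,\epsilon')$. If $w=\rho$, the exponent equals $1-R$. Otherwise $\rho<\epsilon'$, so $R\geq\Delta_+/4$ and the exponent is at most $1-R+\epsilon'\Delta_+\leq1-(1-4\epsilon')R$. In both cases $\log(1/w)\leq(1-\rho)/\epsilon'$. Since $R=\Delta_+(1-\rho)^2$, this gives $\mu\log(1/w)\leq\epsilon'R$. By Markov's inequality,
\[
\Pr(d_i^+-d_i^-\leq\mu)\leq w^{-\mu}\,\E\,w^{d_i^+-d_i^-}\leq e^{1-(1-5\epsilon')R}\leq e\,n^{-1-\epsilon/2}.
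\]
Finally, $\Delta_+\geq\log n$, so the standard Chernoff bound gives $\Pr(d_i^-\geq6\Delta_+)\leq2^{-6\Delta_+}\leq n^{-4}$. A union bound over the vertices completes the proof.
\end{proof}

\end{document}
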